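\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{recol}[thm]{Recollection}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\pcom}{^{\wedge}_p}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Cotor}{\operatorname{Cotor}}
\newcommand{\cS}{\overline{\Sigma}}

\begin{document}
\title{A converse to Venkov's finite generation theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected space with finite-dimensional rational cohomology has a finitely generated integral cohomology ring if and only if it is the Borel construction of a compact Lie group acting on a space with finitely generated homology. This follows from a description of all $p$-complete homotopy types with Noetherian mod $p$ cohomology, valid at every prime: they are exactly the retracts, as spaces, of finite complexes built from cells $D^n\times BP$, with $P$ a $p$-toral group, along injective attaching maps. The proof extends the centralizer and quotient methods of $p$-compact group theory to spaces with no finiteness condition on their loop space. The usual induction on dimension is replaced by a Smith-theoretic monotonicity argument along tori.
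\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine, up to $p$-completion, the homotopy types whose mod $p$ cohomology ring is finitely generated. Venkov's argument \cite{Ve}, in the form given by Quillen \cite{Qu}, shows that a compact Lie group acting on a finite complex has a finitely generated equivariant cohomology ring. Our main theorem says that a mechanism of this kind lies behind every instance of finite generation. It has the following consequence, in which no completions appear.

\begin{thm}[Converse to Venkov's theorem; integral version]\label{integral}
Let $X$ be a connected CW complex with $\dim_\Q H^*(X;\Q)<\infty$. The following are equivalent.
\begin{enumerate}
\item $H^*(X;\Z)$ is a finitely generated ring.
\item $X\simeq Y_{hG}$, where $G$ is a compact Lie group and $Y$ is a $G$-space such that $\bigoplus_iH_i(Y;\Z)$ is finitely generated.
\end{enumerate}
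In this case one can take $G=\U(n)$. If $X$ is simply connected, one can take $G=\SU(n)$ and $Y$ homotopy equivalent to a finite complex.
\end{thm}

Steenrod asked which rings are cohomology rings of spaces. For polynomial rings the answer comes from the classification of $p$-compact groups, completed by Andersen--Grodal \cite{AG} and M{\o}ller \cite{Mol} after \cite{AGMV}. That theory rests on the theorem of Dwyer--Wilkerson \cite{DW94} that a $p$-compact group has a maximal torus and a classifying space with Noetherian cohomology. Here we assume only the last of these properties. The resulting class of spaces contains all finite complexes, so there can be no list of its members, and the appropriate answer is a cell structure, as in Wall's theory of finiteness \cite{Wa}.

We now introduce the terms needed for the precise statement. Fix a prime $p$ and write $H^*$ for cohomology with coefficients in $\F_p$. We work with $p$-profinite spaces, recalled in Section~\ref{appendix}. Every space has a $p$-profinite completion with the same cohomology, and when the cohomology has finite type its underlying space is the Bousfield--Kan completion. We call $X$ \emph{Noetherian} if $H^*X$ is a finitely generated $\F_p$-algebra. A map $A\to X$ is \emph{injective} if it carries essential maps $B\Z/p\to A$ to essential maps.

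A \emph{$p$-toral group} will mean a discrete group $P$ with a normal subgroup $T\cong(\Z/p^\infty)^r$ of $p$-power index. We call $T$ the \emph{torus} of $P$ and $r$ its \emph{rank}, and we let $BP$ denote the completed classifying space. Thus $BT$ is the completion of $(BS^1)^r$. A \emph{finite $p$-toral complex} is a $p$-profinite space obtained from $\emptyset$ by finitely many homotopy pushouts
\[
K'=K\amalg_{S^{n-1}\times BP}(D^n\times BP),\qquad n\geq0,
\]
where $P$ is $p$-toral and the attaching map $S^{n-1}\times BP\to K$ is injective.

\begin{thm}[Structure of Noetherian spaces]\label{main}
A $p$-profinite space is Noetherian if and only if it is a retract of a finite $p$-toral complex.
\end{thm}

Because the retraction exists on the level of spaces, maps out of $X$ can be constructed one cell at a time. We record two corollaries. Define a \emph{subgroup} of $X$ to be a $p$-toral group $P$ together with an injective map $f:BP\to X$. Two subgroups are \emph{conjugate} if they correspond, up to homotopy, under an isomorphism of groups. A \emph{circle} is a subgroup isomorphic to $\Z/p^\infty$.

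\begin{thm}[Converse to Venkov's theorem; $p$-adic version]\label{padic}
Let $X$ be a connected $p$-profinite space without circles. Then $X$ is Noetherian if and only if there is a map $X\to B\U(n)\pcom$ whose fiber has finite cohomology.
\end{thm}

\begin{thm}[Sylow subgroups, tori and the orbit space]\label{sylow}
Let $X$ be a Noetherian $p$-profinite space.
\begin{enumerate}
\item There are finitely many subgroups of $X$ such that every subgroup is conjugate to a subgroup of one of them.
\item A homogeneous class in $H^*(X;\Z_p)\otimes\Q$ of positive degree which vanishes on every circle is nilpotent.
\item There is a universal map from $X$ to a $p$-profinite space with finite cohomology.
\end{enumerate}
\end{thm}

The rational hypothesis in Theorem~\ref{integral} cannot be removed; see Example~\ref{example}. We do not characterize the Borel constructions among spaces with infinite-dimensional rational cohomology. Theorem~\ref{main} has no such restriction.

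\subsubsection*{Structure of the paper and outline of the proof.}
We compare $X$ with a Noetherian space $A$ mapping to it, starting with $A=\emptyset$. The difference is measured by the \emph{support} of $A\to X$, the set of subgroups of $X$ whose space of lifts to $A$ is not contractible. We shrink the support by attaching cells to $A$. The main difficulty is to show that this process stops, since infinitely many finite subgroups close to a torus might each require cells of their own.

\smallskip\noindent\emph{Prestep (Sections~\ref{quotients} and \ref{weyl}):} We show that Noetherian spaces are closed under centralizers of finite subgroups and under quotients by finite normal subgroups. This gives each finite subgroup a Noetherian Weyl space.

\smallskip\noindent\emph{Step 1 (Section~\ref{first}):} We approximate a suitably maximal subgroup $C$ with central torus by finite subgroups $C_n$. For large $n$ the relative cohomology of the Weyl space of $C_n$ is finite over a polynomial ring on classes of degree two.

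\smallskip\noindent\emph{Step 2 (Section~\ref{second}):} By the localization theorem the ranks of these modules cannot increase with $n$, and once the ranks are constant the degrees of the generators cannot increase. So the tower stabilizes. It follows that $C$ is isolated in the support and that its Weyl space has finite relative cohomology.

\smallskip\noindent\emph{Step 3 (Section~\ref{third}):} Wall's argument now removes one subgroup from the support, and after finitely many such steps the support is empty.

\smallskip\noindent The corollaries are proved in Section~\ref{consequences}. The appendix, Section~\ref{appendix}, states the results that we use from the literature.

\subsubsection*{Related work.}
Rector \cite{Re} described Noetherian unstable algebras up to $F$-isomorphism, and Henn \cite{He} developed their commutative algebra using Lannes' functor \cite{La}. We depend on both. General spaces with Noetherian cohomology were studied in \cite{ACFJS} and \cite{BCHV}. The closest structure theorems concern special classes: $H$-spaces \cite{CCS}, Kac--Moody groups \cite{BK}, $p$-local compact groups \cite{BLO} and pro-$p$ groups \cite{MS}. For periodic cohomology, Adem--Smith \cite{AS} constructed a spherical fibration with finite-dimensional total space. Unitary embeddings of finite loop spaces and of $p$-local groups are treated in \cite{CC}.

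The alternation between centralizers and central quotients is taken from \cite{DW94}, and it also drives the induction in \cite{AG}. Our comodule arguments follow the proof of Duflot's theorem by Broto--Henn \cite{BH}. The use of multiples of the regular representation in Theorem~\ref{padic} follows Pardon's construction of vector bundles on orbispaces \cite{Pa}, where a cell structure is part of the data. We do not use the classification of $p$-compact groups.

\section{Centralizers and quotients of Noetherian spaces}\label{quotients}

Until Section~\ref{consequences}, \emph{space} means $p$-profinite space, and all limits and colimits are homotopy limits and colimits of such. The letters $V$ and $E$ denote elementary abelian $p$-groups. A map $A\to X$ is \emph{finite} if $H^*A$ is a finitely generated $H^*X$-module.

\begin{lemma}\label{injfin}
A map between Noetherian spaces is injective if and only if it is finite.
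\end{lemma}

\begin{proof}
By Recollection~\ref{unstable}(1), a map out of $BE$ is injective if and only if it is finite. Finite maps compose, so they are injective. The converse is Recollection~\ref{unstable}(4), applied to the cohomology of the source as a module over itself.
\end{proof}

The next result contains the easy half of Theorem~\ref{main}.

\begin{prop}\label{easy}
If $A_1\leftarrow A_0\to A_2$ are injective maps of Noetherian spaces, then their pushout $X$ is Noetherian. Hence retracts of finite $p$-toral complexes are Noetherian.
\end{prop}

\begin{proof}
Let $d$ bound the dimensions of the elementary abelian subgroups of the $A_i$. For $\dim E\leq d$ the polynomials
\[
\prod_{\lambda\in H^1BE}(t+\beta\lambda)^{p^{d-\dim E}}\in H^*(BE)[t]
\]
are compatible with restriction along injections, and $H^*BE$ is finite over their coefficients. By Recollection~\ref{unstable}(2), the $p^k$th powers of the coefficients come from classes in $H^*A_1$ and in $H^*A_2$ for some $k$. The images of corresponding classes in $H^*A_0$ differ by nilpotent elements. After increasing $k$ they agree, so the classes come from $H^*X$. By Recollection~\ref{unstable}(4) each $H^*A_i$ is finite over the subalgebra they generate, and by the Mayer--Vietoris sequence so is $H^*X$.

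For the last claim, the projection $S^{n-1}\times BP\to BP$ is a finite map of Noetherian spaces, and the cohomology of a retract is a quotient ring.
\end{proof}

\begin{lemma}\label{fixed}
Let a finite $p$-group $S$ act on a Noetherian space $F$. Then $F_{hS}$ and $F^{hS}$ are Noetherian, and $F^{hS}\to F$ is injective. In particular $F^{BS}$ is Noetherian and has finitely many components.
\end{lemma}

\begin{proof}
The claim about $F_{hS}$ is Evens' argument \cite{Ev}. Let $y$ run through generators of the even part of $H^*F$. The Evens norm of $1+y$ restricts to $\prod_{s\in S}(1+sy)$ on $F$. So the $E_2$-term $H^*(S;H^*F)$ is finite over the algebra generated by the homogeneous parts of these norms and the even part of $H^*BS$. The same then holds for $H^*F_{hS}$.

If $|S|=p$, then $F^{hS}$ is a fiber of $(F_{hS})^{BS}\to(BS)^{BS}$. It is thus a finite cover of a union of components of $(F_{hS})^{BS}$, and so it is finite over $F_{hS}$ by Recollection~\ref{unstable}(3). This proves the claims about $F^{hS}$. In general choose a central subgroup $S'$ of order $p$ and use $F^{hS}=(F^{hS'})^{h(S/S')}$.
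\end{proof}

A \emph{$P$-gerbe} is a map $Y\to Z$ whose fibers are equivalent to $BP$. It is \emph{faithful} if the inclusions of the fibers are injective. If $S$ is a finite $p$-group, the pullback of a $P$-gerbe along $w:BS\to Z$ is the classifying space of an extension $R$ of $S$ by $P$. We write $\tilde w:BR\to Y$ for the resulting map.

\begin{lemma}\label{gerbeinj}
For a faithful gerbe, $w$ is injective if and only if $\tilde w$ is injective.
\end{lemma}

\begin{proof}
A subgroup of order $p$ in $R$ either lies in $P$ or embeds in $S$. So $\tilde w$ is injective if $w$ is. For the converse we may take $|S|=p$. If $w$ is null, then $\tilde w$ factors through a map $BR\to BP$. Such a map is not injective, since $R$ does not embed in $P$.
\end{proof}

\begin{prop}\label{quotient}
Let $Y\to Z$ be a faithful $P$-gerbe with $P$ finite. If $Y$ is Noetherian, then so is $Z$.
\end{prop}

\begin{proof}
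We may assume that $Z$ is connected and $P\neq1$. The pro-$p$ group $\pi_1Z$ fixes a central subgroup $V\leq P$ of order $p$. So the gerbe factors as $Y\to Y/V\to Z$, and both factors are faithful by Lemma~\ref{gerbeinj}. By induction we may take $P=V$. Then $Y$ is the fiber of a map $Z\to K(V,2)$, and $BV$ acts on $Y$.

Put $H=H^*BV$, and let $B$ and $\mathfrak p$ be the image and kernel of the map of comodule algebras $H^*Y\to H$. Then $B$ is a non-trivial sub-Hopf algebra closed under Steenrod operations. Hence either $B=H$ or $B=\F_p[x^{p^k}]$, where $x$ is the polynomial generator of $H$.

We first find finitely many classes $z_i\in H^*Z$, of positive even degree, such that $\mathfrak p$ is nilpotent modulo $(z_i)$. Let $BE\to Y$ be injective. Its extension $B(V\times E)\to Y$ by the action factors through an injective map on a quotient of $V\times E$, by Recollection~\ref{unstable}(2). This quotient contains $V$, so it is the isomorphic image of $V\times E'$ for some $E'\leq E$. Thus $BE\to Y$ factors through the injective equivariant map $B(V\times E')\to Y$. The induced map $BE'\to Z$ is injective by Lemma~\ref{gerbeinj}, hence finite. Only finitely many such maps are needed, so we can choose the $z_i$ with each $H^*BE'$ finite over them. Every prime of $H^*Y$ is pulled back from some $H^*B(V\times E')$. If it contains the $z_i$, it is pulled back from $H$, and so contains $\mathfrak p$. This proves the claim.

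Let $M$ be the Koszul complex of the cochain algebra $C^*Z$ on the $z_i$, and put $N=H^*(M\otimes_{C^*Z}C^*Y)$. This is a finitely generated $H^*Y$-module with a compatible $H$-coaction, and $\mathfrak p$ acts nilpotently on it. Each $\mathfrak p^jN/\mathfrak p^{j+1}N$ is a finitely generated $B$-module with a compatible coaction. In such a module a non-zero element $a$ of lowest degree is primitive. The coaction of $ba$ has the component $b\otimes a$, so $Ba$ is a shift of $B$, and the quotient by $Ba$ needs fewer generators. Hence $N$ has a finite filtration by subcomodules whose quotients are shifts of $B$.

Descent along $Y\to Z$ gives the Rothenberg--Steenrod spectral sequence
\[
\Cotor_H(\F_p,N)\Longrightarrow H^*M.
\]
It is a module over the spectral sequence $\Cotor_H(\F_p,\F_p)\Rightarrow H^*K(V,2)$, which collapses by the Cartan--Serre calculation. The dual of the finite Hopf algebra $H/\!/B$ is an algebra retract of the dual of $H$. So
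\[
\Cotor_H(\F_p,B)=\Cotor_{H/\!/B}(\F_p,\F_p)
\]
is a finitely generated quotient algebra of $\Cotor_H(\F_p,\F_p)$. It follows that $H^*M$ is finite over an algebra generated by finitely many even classes $u_j$ from $H^*K(V,2)$. By the graded Nakayama lemma, applied to one $z_i$ at a time, $H^*Z$ is finite over $\F_p[z_i,u_j]$.
\end{proof}

\begin{lemma}\label{kernel}
Let $X$ be Noetherian, let $P$ be a normal subgroup of a $p$-toral group $R$, and let $f:BR\to X$ be injective on $P$. If $g\in R$ has order $p$ and $f$ is null on $\langle g\rangle$, then $g$ centralizes $P$.
\end{lemma}

\begin{proof}
Since $P$ is a union of finite $g$-invariant subgroups, we may take $R$ finite. Choose a series $1=P_0<\dots<P_k=P$ with $[R,P_i]\leq P_{i-1}$. Suppose that $g$ centralizes $P_{i-1}$ but not $z\in P_i$. Then $zgz^{-1}=cg$ with $1\neq c\in P_{i-1}$. The elements $g$ and $cg$ commute and have order $p$, and $f$ is null on both. By Recollection~\ref{unstable}(2) it is null on $\langle c\rangle$, a contradiction.
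\end{proof}

\section{Preliminaries on supports and Weyl spaces}\label{weyl}

Fix an injective map $A\to X$ of Noetherian spaces. For $f:BP\to X$ let $L_f(A)$ be the fiber of $A^{BP}\to X^{BP}$ over $f$, that is, the space of lifts of $f$. By Recollection~\ref{profinite}, the functor $L_f$ preserves finite colimits of spaces over $X$.

The \emph{support} $\Sigma(A)$ is the set of subgroups $(P,f)$ of $X$ for which $L_f(A)$ is not contractible. The \emph{closed support} $\cS(A)$ consists of the subgroups all of whose finite subgroups lie in $\Sigma(A)$. Taking $P=1$ shows that $A\to X$ is an equivalence if $\Sigma(A)$ is empty.

\begin{lemma}\label{down}
The set $\Sigma(A)$ is closed under passage to subgroups. In particular $\Sigma(A)\subseteq\cS(A)$.
\end{lemma}

\begin{proof}
Suppose that $L_{f|Q}(A)$ is contractible for some $Q\leq P$. This property passes to unions of chains, so we may take $Q$ maximal. If $Q\neq P$, then $Q$ is normal of index $p$ in some $Q'\leq P$, by Recollection~\ref{toral}. But then $L_{f|Q'}(A)=L_{f|Q}(A)^{h(Q'/Q)}$ is contractible.
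\end{proof}

\begin{construction}[Weyl spaces]\label{weylspace}
Let $P$ be $p$-toral, and let $\Out(P)\to\Gamma$ be a homomorphism to a finite group with open pro-$p$ kernel. Put
\[
Z_P(X)=(X^{BP}\times\Gamma)_{h\Aut(BP)},\qquad Y_P(X)=(X^{BP}\times\Gamma\times BP)_{h\Aut(BP)}.
\]
These are $p$-profinite because of the condition on the kernel, and $\Gamma$ acts on them. The projection $Y_P(X)\to Z_P(X)$ is a $P$-gerbe, and evaluation gives a $\Gamma$-invariant map $Y_P(X)\to X$.

A map $K\to Z_P(X)$ is the same as a $P$-gerbe $\tilde K\to K$, a map $\tilde K\to X$, and a trivialization of the principal $\Gamma$-cover of $K$ associated to the gerbe. We call the trivialization a \emph{level structure}.

In particular, let $S$ be a finite $p$-group acting through a homomorphism $S\to\Gamma$. A point $w\in Z_P(X)^{hS}$ determines an extension $R$ of $S$ by $P$, inducing the given homomorphism to $\Gamma$, and a map $f_w:BR\to X$. Moreover
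\begin{equation}\label{lifts}
\text{the fiber of }Z_P(A)^{hS}\to Z_P(X)^{hS}\text{ over }w\text{ is }L_{f_w}(A).
\end{equation}
For the trivial action this applies to maps $w:BS\to Z_P(X)$.

The \emph{Weyl space} of a subgroup $(P,f)$ is the union of the components of $Z_P(X)$ which meet $\{f\}\times\Gamma$. These are permuted transitively by $\Gamma$. For a union $Z$ of components of $Z_P(X)$ we write $\partial Z$ for its preimage in $Z_P(A)$. For any space $D$ over $Z$ we put $\partial D=D\times_Z\partial Z$ and abbreviate $H^*(D,\partial D)$ to $H^*(D,\partial)$.
\end{construction}

\begin{lemma}\label{finiteweyl}
Let $Z$ be a component of the Weyl space of a finite subgroup $(P,f)$. Then $\partial Z\to Z$ is a finite map of Noetherian spaces. A map $w:BS\to Z$ is injective if and only if $f_w$ is.
\end{lemma}

\begin{proof}
The gerbe $Y$ over $Z$ is a component of $(X^{BP})_{hG}$, where $G$ is the finite $p$-group $\ker(\Aut(P)\to\Gamma)$. It is faithful because $f$ is injective. So $Y$ and $Z$ are Noetherian by Lemma~\ref{fixed} and Proposition~\ref{quotient}.

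We claim that $Y\to X$ is injective. A map $B\Z/p\to Y$ determines a split extension $P\rtimes\langle g\rangle$ and a map from its classifying space to $X$. If the composite $B\Z/p\to X$ is null, then $g$ centralizes $P$ by Lemma~\ref{kernel}. So the map lifts to the cover $X^{BP}$, where it is null by Lemma~\ref{fixed}. This proves the claim, and the last statement follows from Lemma~\ref{gerbeinj}.

The same arguments apply to the finitely many components of $\partial Z$. Since $A\to X$ is injective, so is $\partial Z\to Z$.
\end{proof}

We also need two standard facts of Smith theory for pairs. Here a pair means any map $\partial Z\to Z$.

\begin{lemma}\label{smith}
Let a finite $p$-group $S$ act on a pair with $H^*(Z,\partial Z)$ finite.
\begin{enumerate}
\item $H^*(Z^{hS},\partial Z^{hS})$ is finite.
\item If $\partial Z^{hS'}\to Z^{hS'}$ is an equivalence for each $S'\leq S$ of order $p$, then $H^*(Z_{hS},\partial Z_{hS})$ is finite.
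\end{enumerate}
\end{lemma}

\begin{proof}
The unstable $H^*BS$-module $M=H^*(Z_{hS},\partial Z_{hS})$ is finitely generated. For $V\leq S$, the component of $T_VM$ at the inclusion is the $C_S(V)$-equivariant cohomology of $(Z^{hV},\partial Z^{hV})$. If $S=V$, this component is $H^*BV\otimes H^*(Z^{hV},\partial Z^{hV})$, and it is finite over $H^*BV$ by Recollection~\ref{unstable}(3). This gives (1) for $|S|=p$, and the general case follows by induction. Under the hypothesis of (2) these components vanish for all $V\neq0$. So $M$ is finite over $\F_p$ by Recollection~\ref{unstable}(4).
\end{proof}

\section{First part of the proof of Theorem~\ref{main}: The tower of Weyl spaces}\label{first}

In this section and the next we consider a subgroup $(C,f)$ of $X$, with torus $T$ of rank $r\geq0$, which satisfies the following condition.
\begin{itemize}
\item[$(\star)$] $(C,f)\in\cS(A)$, the torus $T$ is central in $C$, and $(C,f)$ is not contained with index $p$ in a member of $\cS(A)$ in which $T$ is central.
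\end{itemize}
Let $T_n$ be the $p^n$-torsion of $T$, and put $V=T_1$. Write $C=QT$ with $Q$ a finite subgroup, of exponent dividing $p^m$. For $n\geq m$ put
\[
C_n=QT_n=\{g\in C\mid g^{p^n}=1\}.
\]
For $m\leq j\leq n$ the map $g\mapsto g^{p^j}$ induces an isomorphism $C_n/C_j\cong T_{n-j}$, which commutes with all automorphisms of $C_n$. We use it to identify $C_n/C_{n-1}$ with $V$.

Let $\Gamma=\Out(C_{m+2})$ and $C_\infty=C$. For $m+2\leq n\leq\infty$ the restriction $\Out(C_n)\to\Gamma$ has pro-$p$ kernel, because an automorphism which is trivial on $C_m$ and on the $p$-torsion of $C_n/C_m$ is a pro-$p$ element. Let $Z_n$ be the component of $Z_{C_n}(X)$ containing $(f|C_n,1)$, and let $Y_n\to Z_n$ be the gerbe over it.

For finite $n$, the fiberwise quotient $U_n=Y_n/C_{n-1}\to Z_n$ is a $V$-gerbe with trivial monodromy. It is therefore classified by an element
\[
e_n\in H^2(Z_n;V),
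\]
which we regard as an $r$-tuple of classes by choosing a basis of $V$. The $T_2$-gerbe $Y_n/C_{n-2}\to Z_n$ also has trivial monodromy. So $e_n$ lifts to $H^2(Z_n;T_2)$, and $\beta e_n=0$. Thus $e_n$ defines a map of unstable algebras from $\Lambda=H^*BT$, a polynomial ring on $r$ generators, to $H^*Z_n$.

The $C_n$-gerbe $Y_{n+1}\to U_{n+1}$ inherits a level structure and a map to $X$. It is classified by a map $U_{n+1}\to Z_n$. Let $v_n:BV\to Z_n$ be the restriction of this map to a fiber of $U_{n+1}\to Z_{n+1}$. Then $v_n^*e_n$ is the class of the extension $C_{n+1}/C_{n-1}\cong(\Z/p^2)^r$. So, up to sign, $v_n$ induces the restriction map $\iota:\Lambda\to H^*BV$ of the inclusion $V\leq T$.

The action of $BV$ on $U_{n+1}$ gives a map to the component of $v_n$ in $Z_n^{BV}$, and we claim that it is an equivalence:
\begin{equation}\label{centralizer}
U_{n+1}\xrightarrow{\ \simeq\ }(Z_n^{BV})_{v_n}.
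\end{equation}
Indeed, by Construction~\ref{weylspace} a map from $K$ to the right-hand side consists of a point of $\map(K,Z_{n+1})$, with gerbe $\tilde K\to K$ say, and a trivialization $\tilde K/C_n\simeq K\times BV$ of the associated principal $BV$-fibration. Such a trivialization is a section of $\tilde K/C_n\to K$, that is, a lift to $U_{n+1}$. The same description identifies $\partial U_{n+1}$ with the preimage of this component in $(\partial Z_n)^{BV}$.

Put $M_n=H^*(Z_n,\partial)$. By Lannes' theorem and \eqref{centralizer},
\begin{equation}\label{tfunctor}
H^*(U_{n+1},\partial)=T_V(M_n;v_n).
\end{equation}

\begin{prop}\label{fg}
For all large $n$, the module $M_n$ is finitely generated over $\Lambda$.
\end{prop}

\begin{proof}
By Lemma~\ref{finiteweyl}, $M_n$ is finitely generated over the Noetherian algebra $H^*Z_n$. By Recollection~\ref{unstable}(1) and (4), together with \eqref{lifts} and Lemma~\ref{down}, it suffices to show that $w^*e_n\neq0$ for every essential $w:B\Z/p\to Z_n$ with $L_{f_w}(A)$ not contractible.

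Suppose that this fails for infinitely many $n$. For each of them, Lemma~\ref{finiteweyl} gives a member $R$ of $\Sigma(A)$ which contains $(C_n,f|C_n)$ with index $p$. Since $w^*e_n=0$, there is an element $g\in R\setminus C_n$ with $g^p\in C_{n-1}$. Because of the level structure, $g$ centralizes $T_2$.

Let $u$ be the automorphism induced by $g$ on $B=C_n/C_m\cong(\Z/p^{n-m})^r$, which we write additively. Then $u^p=1$ and $u\equiv1\bmod p^2$. So $\nu=1+u+\dots+u^{p-1}$ is $p$ times an automorphism of $B$. The image of $g^p$ lies in $pB=\nu B$, and replacing $g$ by $bg$ changes this image by $\nu b$. We may therefore assume that $g^p\in C_m$. The equation $(u-1)\nu=0$ gives $p(u-1)=0$, so $g$ centralizes $T_{n-m-1}$.

Now $D=\langle C_m,g\rangle$ contains $C_m$ with index $p$. For $m\leq k<n-m$ the subgroup $DT_k\leq R$ is the central product of $D$ and $T_k$ over $T_m$. Passing to a subsequence, we may assume that the extension $C_m\leq D$ is independent of $n$. Then for every $k\geq m$ the set of homotopy classes of maps $B(DT_k)\to X$ which extend $f|C_k$ and lie in $\Sigma(A)$ is non-empty. These sets are finite by Lemma~\ref{fixed}, so their inverse limit is non-empty. An element of the limit makes the central product $DT$ a member of $\cS(A)$ containing $(C,f)$ with index $p$. This contradicts $(\star)$.
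\end{proof}

\section{Second part of the proof of Theorem~\ref{main}: Stabilization}\label{second}

We keep the notation of Section~\ref{first}. The homotopy classes of maps $BC\to X$ which lie in $\cS(A)$ form a closed subset $\cS_C$ of the profinite set $\pi_0X^{BC}=\lim_n\pi_0X^{BC_n}$.

\begin{thm}\label{stable}
Suppose that $(C,f)$ satisfies $(\star)$, and let $Z$ be its Weyl space.
\begin{enumerate}
\item $H^*(Z,\partial)$ is finite and non-zero. In particular $(C,f)\in\Sigma(A)$.
\item The $\Aut(C)$-orbit of $f$ is open in $\cS_C$.
\end{enumerate}
\end{thm}

\begin{proof}
Throughout, $n$ is large enough for Proposition~\ref{fg} to apply. Let $K_n$ be the cohomology of the Koszul complex $C^*(Z_n,\partial)/e_n$. It is finite-dimensional and non-negatively graded. Let $b_n$ be its dimension, and let $s_n$ be the sum of the degrees of a homogeneous basis.

\smallskip\noindent\emph{Step 1: If $v:BV\to Z_n$ induces $\iota$ on $\Lambda$, then $T_V(M_n;v)$ is free over $\Lambda$.}
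This is Duflot's argument. Write $N=T_V(M_n;v)$. The action of $BV$ on the mapping space gives a coaction $N\to H^*BV\otimes N$. Let $\Lambda$ act on the target through the coaction on $H^*((Z_n^{BV})_v)$. Then the coaction on $N$ is $\Lambda$-linear and is split by the counit. Filter $H^*BV\otimes N$ by the degree in $N$. The quotients are sums of shifts of $H^*BV$ with $\Lambda$ acting through $\iota$, so they are free. Hence $N$ is a graded summand of a free module, and is free.

\smallskip\noindent\emph{Step 2: The free module $H^*(U_{n+1},\partial)$ has $K_{n+1}$ as its graded space of generators.}
The classes $e_{n+1}$ are canonically null on $U_{n+1}$. We therefore have maps
\[
C^*(Z_{n+1},\partial)/e_{n+1}\longrightarrow C^*(U_{n+1},\partial)\longrightarrow C^*(U_{n+1},\partial)/e_n,
\]
which are natural for base change over $Z_{n+1}$. Over a point, the source has a basis mapping to the square-free monomials in a basis of $H^1BV$. These monomials form a basis of $H^*BV$ over $\Lambda$, so over a point the composite is an equivalence. By the Serre spectral sequence it is an equivalence over $(Z_{n+1},\partial)$. The claim follows from Step 1 and \eqref{tfunctor}.

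\smallskip\noindent\emph{Step 3: For large $n$, the map $M_n\to H^*(U_{n+1},\partial)$ is an isomorphism, and $T_V(M_n;v)=0$ for every $v\not\simeq v_n$ inducing $\iota$.}
Since $C^*Z_n$ is an $E_\infty$-algebra, cocycles representing $e_n$ make $C^*(Z_n,\partial)$ a differential graded $\Lambda$-module. Its minimal free model has the form $(\Lambda\otimes K_n,d)$. So $\rank_\Lambda M_n=b_n-2\rank d$. The localization theorem, Recollection~\ref{unstable}(5), says that
\[
M_n\longrightarrow T_V(M_n;\iota)=\bigoplus_{v\text{ inducing }\iota}T_V(M_n;v)
\]
is an isomorphism over the fraction field of $\Lambda$. With Step 2 we obtain
\[
b_{n+1}\leq\rank_\Lambda M_n\leq b_n.
\]
So both inequalities are equalities for large $n$. The summands with $v\not\simeq v_n$ then have rank zero, and they vanish by Step 1. Also $d=0$. Thus $M_n\to H^*(U_{n+1},\partial)$ is an injection $\Lambda\otimes K_n\to\Lambda\otimes K_{n+1}$ of free graded modules of equal rank. Its determinant is a non-zero polynomial of degree $s_n-s_{n+1}$. So the non-negative integers $s_n$ are eventually constant, and from then on the determinant is a unit.

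\smallskip\noindent\emph{Step 4: Proof of (1).}
Fix $j$ such that Step 3 holds for $n\geq j$. Base change along $Y_n/C_j\to Z_n$ preserves isomorphisms in relative cohomology, by Recollection~\ref{profinite}(1). So $H^*(Y_n/C_j,\partial)\to H^*(Y_{n+1}/C_j,\partial)$ is an isomorphism for $n\geq j$. Since $X^{BC}=\lim X^{BC_n}$ and $\Aut(C)=\lim\Aut(C_n)$, we have $Y_\infty=\lim Y_n$. Hence $Y_\infty/C_j=\lim Y_n/C_j$, and likewise for $A$. As $Y_j/C_j=Z_j$, it follows that
\[
H^*(Y_\infty/C_j,\partial)\cong M_j.
\]
The fiber of $Y_\infty/C_j\to Z_\infty$ is $B(T/T_j)$. The classes $e_j$ restrict to polynomial generators of its cohomology, as one sees by restricting further to $BV$. By the Leray--Hirsch theorem,
\[
M_j\cong\Lambda\otimes H^*(Z_\infty,\partial).
\]
So $H^*(Z_\infty,\partial)$ is finite by Proposition~\ref{fg}. It is non-zero because $\partial Z_j\to Z_j$ has the non-contractible fiber $L_{f|C_j}(A)$. Finally, $Z$ is a finite union of translates of $Z_\infty$, and the fiber of $\partial Z\to Z$ is $L_f(A)$.

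\smallskip\noindent\emph{Step 5: Proof of (2).}
Let $f'\in\cS_C$ agree with $f$ on $C_j$. Suppose that $(f'|C_n,1)$ lies in $Z_n$ for some $n\geq j$. Then $f'|C_{n+1}$ defines a map $v:BV\to Z_n$ inducing $\iota$, and $T_V(M_n;v)\neq0$ by \eqref{lifts}. Step 3 gives $v\simeq v_n$, so $(f'|C_{n+1},1)$ lies in $Z_{n+1}$. By induction, $f'|C_n$ lies in the $\Aut(C_n)$-orbit of $f|C_n$ for every $n$. By compactness, $f'$ lies in the $\Aut(C)$-orbit of $f$.
\end{proof}

\section{Third and final part of the proof of Theorem~\ref{main}: Attaching cells}\label{third}

We first pass from $C$ to the subgroups which contain it with finite index.

\begin{lemma}\label{over}
Suppose that $(C,f)$ satisfies $(\star)$.
\begin{enumerate}
\item Only finitely many conjugacy classes of members of $\Sigma(A)$ contain $(C,f)$ with finite index.
\item Let $P$ be such a member, with $[P:C]$ maximal. Then $P$ has a Weyl space $Z'$, formed with a finite group $\Gamma'$, such that $H^*(Z'_{hS},\partial Z'_{hS})$ is finite for every $p$-subgroup $S\leq\Gamma'$.
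\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ and $\Gamma$ be as in Theorem~\ref{stable}, and let $P\in\Sigma(A)$ contain $C$ with finite index. By $(\star)$ and Lemma~\ref{down} we have $C=C_P(T)$. So $C$ is characteristic in $P$, and $\bar P=P/C$ acts faithfully on $T$. A finite subgroup of $\operatorname{GL}_r(\Z_p)$ injects modulo $p^2$, so $\bar P$ embeds in $\Gamma$. Put $\Gamma'=N_\Gamma(\bar P)/\bar P$. Restriction gives a homomorphism $\Out(P)\to\Gamma'$. Its kernel is pro-$p$, since an automorphism of $P$ which is trivial on $C_{m+2}$ is trivial on $\bar P$ and is a pro-$p$ element on $C$. Let $Z'$ be the resulting Weyl space of $P$.

A $P$-gerbe $\tilde K\to K$ is a $C$-gerbe over $\tilde K/C$. The associated $\Gamma$-cover of $\tilde K/C$ is a bundle of $\Gamma$-sets over $K$, with fiber $\Gamma/\bar P$ and structure group $\Gamma'$. So a level structure for $\Gamma'$ is the same as an equivalence $\tilde K/C\simeq K\times B\bar P$ over $K\times B\Gamma$. This identifies $Z'$ with a union of components of $Z^{h\bar P}$, and $\partial Z'$ with its preimage in $\partial Z^{h\bar P}$.

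By Theorem~\ref{stable} and Lemma~\ref{smith}(1), $H^*(Z^{h\bar P},\partial Z^{h\bar P})$ is finite. Hence $H^*(Z',\partial)$ is finite, and only finitely many components of $Z^{h\bar P}$ have non-zero relative cohomology. Each component determines the conjugacy class of $P$, and $\Gamma$ has finitely many subgroups. This proves (1).

For (2), let $S'\leq\Gamma'$ have order $p$, and let $w\in(Z')^{hS'}$. The associated extension $R$ acts non-trivially on $P$ modulo inner automorphisms. So no element of $R\setminus P$ centralizes $P$, and $f_w$ is injective by Lemma~\ref{kernel}. By the maximality of $P$, the space $L_{f_w}(A)$ is contractible. Now apply \eqref{lifts} and Lemma~\ref{smith}(2).
\end{proof}

Call a map $A\to A'$ \emph{finitely dominated} if $A'$ is a retract, under $A$, of a space obtained from $A$ by attaching finitely many cells $D^n\times BP$ along injective maps. These maps are closed under composition. Indeed, if $s:A'\to K$ has a left inverse, then cells attached to $A'$ can be attached to $K$ through $s$. The new attaching maps are injective, and the retraction extends over the cells.

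\begin{prop}\label{remove}
Let $(P,f)$ be as in Lemma~\ref{over}(2). There is a factorization $A\to A'\to X$ such that $A\to A'$ is finitely dominated, $A'\to X$ is an injective map of Noetherian spaces, and
\[
\Sigma(A')\subseteq\Sigma(A),\qquad(P,f)\notin\Sigma(A').
\]
\end{prop}

\begin{proof}
Write $Z$ and $\Gamma$ for $Z'$ and $\Gamma'$, and let $Y\to Z$ be the gerbe. We construct $\Gamma$-spaces
\[
\partial Z=D_{-1}\to D_0\to D_1\to\dots\to Z
\]
with $H^i(Z,D_k)=0$ for $i\leq k$, where $D_k$ is obtained from $D_{k-1}$ by attaching finitely many free cells $\Gamma\times D^k$. The group $H^k(Z,D_{k-1})$ is finite. By Recollection~\ref{profinite}(4), any non-zero class in it is detected by a cell. Attaching the orbit of that cell makes the group smaller and leaves the lower groups zero. So finitely many orbits suffice.

Let $S$ be a Sylow $p$-subgroup of $\Gamma$. By Lemma~\ref{over}, $H^*(Z_{hS},\partial Z_{hS})$ vanishes above some degree $d$. Finite local systems of $\F_p$-vector spaces on $Z_{hS}$ are unipotent. By transfer, the $\Gamma$-equivariant cohomology of $(Z,\partial Z)$ therefore vanishes above degree $d$ for every finite equivariant local system of $\F_p$-vector spaces. The fibers of $D_k\to Z$ are $(k-1)$-connected. By obstruction theory, $D_k\to Z$ has an equivariant section under $\partial Z$ for all $k\geq d+2$.

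For a $\Gamma$-space $D$ under $\partial Z$ and over $Z$, define a space under $A$ and over $X$ by
\[
A_D=A\amalg_{(\partial Y)_{h\Gamma}}(D\times_ZY)_{h\Gamma}.
\]
This construction preserves pushouts. It turns the attachment of $\Gamma\times D^k$ into the attachment of a cell $D^k\times BP$, which maps to $X$ by a conjugate of $f$. The attaching map of this cell is injective because its composite with the map to $X$ is. By the Mayer--Vietoris sequence, $A_{D_k}\to X$ is finite. Put $A'=A_Z$. For all $k\geq d+2$, this is a retract of $A_{D_k}$ under $A$ and over $X$. So $A\to A'$ is finitely dominated and $A'\to X$ is finite.

Let $(Q,g)$ be a subgroup not in $\Sigma(A)$. By Lemma~\ref{down}, $g$ does not factor through $f$, so $L_g(BP)$ is empty. Since $L_g$ preserves finite colimits, $L_g(A_{D_k})=L_g(A)$ is contractible. So is its retract $L_g(A')$.

Finally, the gerbe $D\times_ZY\to D$ gives a natural map
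\[
D\longrightarrow Z\times_{Z_P(X)}Z_P(A_D)
\]
over $Z$. The fiber of the target is $L_f(A_D)$. The map is an equivalence for $D=\partial Z$. For a free orbit the corresponding map is $\Gamma\to Z\times_{Z_P(X)}Z_P(BP)$. This is also an equivalence: injective self-maps of $BP$ are equivalences, so the target is $(\Aut(BP)\times\Gamma)_{h\Aut(BP)}=\Gamma$. On fibers both sides preserve finite colimits, so the map is an equivalence for $D=D_k$. Hence $L_f(A_{D_k})$ is $(k-1)$-connected. Since $L_f(A')$ is a retract of this space for all large $k$, it is contractible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
One direction is Proposition~\ref{easy}. For the other we show that every injective map $A\to X$ of Noetherian spaces is finitely dominated. The theorem is the case $A=\emptyset$.

We may assume that $\cS(A)$ is non-empty. Elementary abelian subgroups of $X$ have dimension at most the Krull dimension $\delta$ of $H^*X$. So the members of $\cS(A)$ have a maximal rank $r$. There is a $c$ such that no member of $\Sigma(A)$ is isomorphic to $(\Z/p^c)^{r+1}$. Otherwise an inverse limit of non-empty finite sets of homotopy classes would give a torus of rank $r+1$ in $\cS(A)$.

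Let $C\in\cS(A)$ have a central torus $T$ of rank $r$, and let $B$ be a maximal abelian normal subgroup of $C$. Then $B\cong T\times B'$, where $B'$ has exponent less than $p^c$ and is generated by at most $\delta$ elements. As $C$ is nilpotent, $C/B$ acts faithfully on $B$. It acts trivially on $T$, so each of its elements is determined by a homomorphism $B'\to B$. Thus $|C/T|$ is bounded. Let $q$ be its largest value.

Each such $C$ with $|C/T|=q$ satisfies $(\star)$. These groups fall into finitely many isomorphism types, because $H^2(C/T;T)$ is finite. For each type, the compact set $\cS_C$ is a disjoint union of open orbits by Theorem~\ref{stable}(2). So there are finitely many conjugacy classes of such $C$. Let $\mu$ be the number of conjugacy classes of members of $\Sigma(A)$ which contain one of them with finite index. Then $\mu$ is finite by Lemma~\ref{over}(1), and $\mu\geq1$ by Theorem~\ref{stable}(1).

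Apply Proposition~\ref{remove} to one of these subgroups, chosen of maximal index over its torus. Then $\cS(A')\subseteq\cS(A)$. Either $\cS(A')$ is empty, in which case $A'\simeq X$, or the triple $(r,q,\mu)$ for $A'$ is lexicographically smaller than the triple for $A$. By induction $A'\to X$ is finitely dominated, and hence so is $A\to X$.
\end{proof}

\section{Proof of the corollaries of Theorem~\ref{main}}\label{consequences}

The proof of Theorem~\ref{main} exhibits a Noetherian space $X$ as a retract of a finite $p$-toral complex $K$ whose cell groups $P_1,\dots,P_\ell$ are subgroups of $X$ under the retraction. The functor $(-)^{BQ}$ preserves finite colimits, so every map $BQ\to K$ factors up to homotopy through some $BP_i$.

\begin{proof}[Proof of Theorem~\ref{padic}]
By the Serre and Eilenberg--Moore spectral sequences, a map $X\to B\U(n)\pcom$ is finite if and only if its fiber has finite cohomology. This proves one direction. For the other it suffices, by Lemma~\ref{injfin}, to construct an injective map $K\to B\U(n)\pcom$. Since $X$ has no circles, the groups $P_i$ are finite.

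Write $k(D)=[D,\Z_p\times B\U\pcom]$ for the $p$-adic $K$-theory ring of $D$. For a finite $p$-group $P$ we have $k(BP)=R(P)\otimes\Z_p$ by Atiyah's theorem. Let $\rho_P$ be the regular representation. Then $\epsilon_P=\rho_P/|P|$ is an idempotent in $k(BP)\otimes\Q$, and it restricts to $\epsilon_Q$ along any injection $Q\to P$.

We claim that there is an idempotent $\epsilon\in k(K)\otimes\Q$ which restricts to $\epsilon_{P_i}$ on each cell, and hence to $\epsilon_Q$ on each subgroup $Q$. Suppose that $\epsilon$ is defined on a subcomplex $K'$, and let $K''=K'\cup(D^j\times BP)$. Recall that a class on a pushout which vanishes on both pieces has square zero. On $S^{j-1}\times BP$ the idempotents $\epsilon$ and $\epsilon_P$ agree on each slice $\{\mathrm{pt}\}\times BP$. So their difference is nilpotent, and they are equal. The resulting pair of idempotents lifts to $k(K'')\otimes\Q$ by the Mayer--Vietoris sequence. The lift is unique modulo a square-zero ideal, so it can be chosen idempotent. This proves the claim.

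Choose $n$ large and divisible by all $|P_i|$, such that $n\epsilon$ comes from $k(K)$. We obtain a map $\kappa:K\to\{n\}\times B\U\pcom$ which restricts on each cell $BP$ to the representation $\rho=(n/|P|)\rho_P$. We lift $\kappa$ to $B\U(n)\pcom$ one cell at a time. By Recollection~\ref{dz}, any lift of $\kappa|BP$ is homotopic to $B\rho$. Moreover the map
\[
\map(BP,B\U(n)\pcom)_{B\rho}\longrightarrow\map(BP,B\U\pcom)_{B\rho}
\]
is the product, over the irreducible characters $\chi$ of $P$, of the stabilization maps $B\U(n\chi(1)/|P|)\pcom\to B\U\pcom$. It is therefore $(2n/|P|)$-connected. For $n$ large compared with the dimensions of the cells, a lift over $S^{j-1}\times BP$ extends over $D^j\times BP$. The resulting map $K\to B\U(n)\pcom$ restricts to a multiple of the regular representation on each subgroup of order $p$. So it is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{integral}]
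Here spaces are ordinary spaces. Assume (2) and embed $G$ in $\U(n)$. The fiber $\U(n)\times_GY$ of $X\to B\U(n)$ has finitely generated homology. By the Serre spectral sequence, $H^*(X;\Z)$ is finite over $H^*(B\U(n);\Z)$. This proves (1).

Assume (1). Then the cohomology groups of $X$, and hence its homology groups, are finitely generated in each degree. Each ring generator of positive degree has a power which is torsion. So there is an integer $N$ such that $H^*(X;\Z[1/N])$ is bounded.

Let $p$ divide $N$. By the Bockstein sequence, $H^*(X;\F_p)$ is a finite module over $H^*(X;\Z)$, so the $p$-profinite completion of $X$ is Noetherian. It has no circles. Indeed, the integral classes of positive degree vanish on any circle, since $H^*(BS^1;\Z_p)$ is a torsion-free domain. But $H^*(BS^1;\F_p)$ would have to be finite over them.

The proof of Theorem~\ref{padic} now gives a finite map $\xi_p:X\to B\U(n)\pcom$ whose class in rationalized $K$-theory is $n$ times an idempotent of rank one. The Chern character of this idempotent is an idempotent with constant term $1$, so it equals $1$. Hence the Chern classes of $\xi_p$ are torsion in $H^*(X;\Z_p)$. Adding trivial summands, we may use the same $n$ for all $p$ dividing $N$. For the other primes let $\xi_p$ be constant.

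The composite of $\prod_p\xi_p$ with rationalization is null, because its target is a product of Eilenberg--Mac\,Lane spaces indexed by the Chern classes. By the arithmetic square there is a map $\xi:X\to B\U(n)$ which induces each $\xi_p$ and is rationally trivial. Let $Y$ be the associated principal $\U(n)$-bundle, so that $X\simeq Y_{h\U(n)}$. The homology of $Y$ is finitely generated in each degree. It is bounded with coefficients in $\Z[1/N]$, and with coefficients in $\F_p$ for each $p$ dividing $N$. So it is bounded integrally, which proves (2).

If $X$ is simply connected, then $H^2(X;\Z)$ is torsion-free, so $c_1(\xi)=0$. The associated principal $\SU(n)$-bundle is simply connected and has finitely generated homology. It is therefore homotopy equivalent to a finite complex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sylow}]
Part (1) follows from the first paragraph of this section. For (2), a class of positive degree which vanishes on all circles vanishes on the torus of each $P_i$, and by transfer on $BP_i$. So its $\ell$th power vanishes on $K$, and hence on $X$.

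For (3), let $F$ have finite cohomology. Then $T_VH^*F=H^*F$, so $F^{BV}\simeq F$. By induction and passage to the limit, $F^{BP}\simeq F$ for all $p$-toral $P$. Replacing each cell $D^n\times BP$ of $K$ by $D^n$ therefore gives a space $|K|$ with finite cohomology and $\map(|K|,F)\simeq\map(K,F)$. The functor $F\mapsto\map(X,F)$ is a retract of this functor, so it is corepresented by a retract of $|K|$.
\end{proof}

\begin{example}\label{example}
Write $H^*(BS^1\times BS^1;\Z)=\Z[y,z]$ and $H^*(S^2\times BS^1;\Z)=\Z[s,u]/(s^2)$. Let $X$ be obtained from $BS^1\times BS^1$ by attaching two copies of $D^3\times BS^1$, along the maps given by $(y,z)\mapsto(u,s)$ and $(y,z)\mapsto(u,u+s)$. A polynomial $h(y,z)$ extends over $X$ exactly when $\partial h/\partial z$ vanishes on the lines $z=0$ and $z=y$. So $y$ and $g=z^2(z-y)^2$ extend, and the long exact sequence shows that $H^*(X;\Z)$ is finite over $\Z[y,g]$.

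The only quadratic polynomials which extend are the multiples of $y^2$. A complex vector bundle on $X$ restricts to a representation of $S^1\times S^1$ by Recollection~\ref{dz}. The sum of the squares of its weights extends over $X$, so all the weights are multiples of $y$. Hence $g$ is not integral over the Chern classes of any bundle. So $X$ satisfies (1) but not (2) of Theorem~\ref{integral}.
\end{example}

\section{Appendix: Properties of $p$-profinite spaces}\label{appendix}

This section states the known results used above.

\begin{recol}[$p$-profinite spaces]\label{profinite}
A $p$-profinite space is a pro-object in the $\infty$-category of spaces with finitely many components and finitely many non-zero homotopy groups, all of which are finite $p$-groups. Its cochains are the colimit of the cochains of the terms. This $\infty$-category has all limits and colimits. For the following see \cite{Mor}, \cite[\S3]{DAG} and \cite[App.~E]{SAG}.
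\begin{enumerate}
\item A map is an equivalence if it induces an isomorphism on $H^*$, or if all its fibers are contractible. The functor $C^*$ takes colimits to limits, cofiltered limits to filtered colimits, and pullbacks to derived tensor products. Consequently finite colimits commute with base change and with cofiltered limits. The functor $\pi_0$ commutes with cofiltered limits.
\item For a finite $p$-group $S$, spaces over $BS$ are the same as $S$-spaces, and $(-)^{hS}$ preserves finite colimits. Lannes' map $T_VH^*X\to H^*(X^{BV})$ is always an isomorphism, and likewise for pairs. In particular, homotopy classes of maps $BV\to X$ correspond to maps of unstable algebras $H^*X\to H^*BV$.
\item A group object $G$ in profinite spaces has a classifying space, and the Borel construction identifies $G$-spaces with spaces over $BG$. Fibrations have Serre spectral sequences.
\item If $H^i(Z,D)=0$ for $i<k$, then the fibers of $D\to Z$ are $(k-2)$-connected, and every non-zero class in $H^k(Z,D)$ is non-zero on some map $(D^k,S^{k-1})\to(Z,D)$. Suppose that a map is equivariant for a finite group and has $(k-1)$-connected fibers, where $k\geq2$. Then it is the limit of a possibly transfinite tower of twisted principal fibrations with fibers $K(M,j)$. Here $j\geq k$ and $M$ is a finite equivariant local system of $\F_p$-vector spaces. The obstruction to extending a section over such a stage lies in relative equivariant cohomology of degree $j+1$.
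\end{enumerate}
\end{recol}

\begin{recol}[Unstable algebras]\label{unstable}
Let $\mathcal K$ be an unstable algebra and $M$ an unstable $\mathcal K$-module. Write $T_V(M;\varphi)$ for the component of $T_VM$ at a map $\varphi:\mathcal K\to H^*BV$. In (2)--(4) we assume that $\mathcal K$ is Noetherian and $M$ is finitely generated.
\begin{enumerate}
\item The map $\varphi$ is finite if and only if it is non-trivial on every subgroup of order $p$. This follows from Serre's theorem \cite{Se} that a Steenrod-invariant ideal of $H^*BV$ defines a union of subspaces of $V$.
\item There are finitely many isomorphism classes of finite maps $\varphi$, and the map $\mathcal K\to\lim_\varphi H^*BV$ over them is an $F$-isomorphism: its kernel is nilpotent, and each element of the limit has a $p^k$th power in the image \cite{Re,BZ}. The elements of $V$ on which a given $\varphi$ is trivial form a subgroup, and $\varphi$ comes from a finite map on the quotient \cite[Props.~4.4 and 4.8]{DW92}.
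\item $T_V\mathcal K$ and $T_VM$ are finitely generated $\mathcal K$-modules \cite{DW91}, \cite[\S1]{He}.
\item Let $R\to\mathcal K$ be a map from a Noetherian graded algebra. If $H^*BV$ is finite over $R$ for every finite $\varphi$ with $T_V(M;\varphi)\neq0$, then $M$ is finite over $R$. Indeed, by \cite[\S1]{He}, $M$ embeds in a finite product of modules, each of which has a finite filtration by shifts of $H^*BV$ for such a $\varphi$.
\item Let $V$ be the $p$-torsion of a torus $T$, let $\iota:H^*BT\to H^*BV$ be restriction, and let $M$ be a finitely generated unstable $H^*BT$-module. Then $M\to T_V(M;\iota)$ becomes an isomorphism after inverting the non-zero classes of degree two. For modules over $H^*BV$ this is the localization theorem of \cite[\S2]{DW91}. The stated form follows by faithfully flat base change along $\iota$, since $T_V$ is exact and preserves tensor products.
\end{enumerate}
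\end{recol}

\begin{recol}[$p$-toral groups]\label{toral}
See \cite{DW94}, \cite[\S3]{DW95} and \cite[\S1]{BLO}. A $p$-toral group $P$ is the union of its finite subgroups $Q$, and $X^{BP}=\lim_QX^{BQ}$. The space $BP$ is Noetherian. Every proper subgroup of $P$ is properly contained in its normalizer, and every injective endomorphism of $P$ is an automorphism. Homotopy classes of maps $BQ\to BP$ between classifying spaces of $p$-toral groups correspond to conjugacy classes of homomorphisms.

The profinite group object $\Aut(BP)$ has identity component $BZ(P)$. Its group of components is $\Out(P)$, which has an open pro-$p$ subgroup. Its classifying space classifies $P$-gerbes. If a normal subgroup $Q\leq P$ is invariant under the monodromy of a $P$-gerbe $Y\to Z$, then the gerbe factors as a $Q$-gerbe $Y\to Y/Q$ followed by a $P/Q$-gerbe.
\end{recol}

\begin{recol}[Maps to unitary groups]\label{dz}
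Let $P$ be a finite $p$-group. The components of $\map(BP,B\U(n)\pcom)$ correspond to the isomorphism classes of $n$-dimensional representations $\rho$ of $P$, and the component of $\rho$ is $BC_{\U(n)}(\rho)\pcom$ \cite{DZ}. Every map from the classifying space of a compact torus to $B\U(n)$ is induced by a representation \cite{No}.
\end{recol}

\begin{thebibliography}{99}
\bibitem{AS} A. Adem and J. H. Smith, \emph{Periodic complexes and group actions}, Ann. of Math. 154 (2001).
\bibitem{ACFJS} K. K. S. Andersen, N. Castellana, V. Franjou, A. Jeanneret and J. Scherer, \emph{Spaces with Noetherian cohomology}, arXiv:1102.2755.
\bibitem{AG} K. K. S. Andersen and J. Grodal, \emph{The classification of $2$-compact groups}, J. Amer. Math. Soc. 22 (2009).
\bibitem{AGMV} K. K. S. Andersen, J. Grodal, J. M. M{\o}ller and A. Viruel, \emph{The classification of $p$-compact groups for $p$ odd}, Ann. of Math. 167 (2008).
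\bibitem{BCHV} T. Barthel, N. Castellana, D. Heard and G. Valenzuela, \emph{On stratification for spaces with Noetherian mod $p$ cohomology}, arXiv:1904.12841.
\bibitem{BH} C. Broto and H.-W. Henn, \emph{Some remarks on central elementary abelian $p$-subgroups and cohomology of classifying spaces}, Quart. J. Math. 44 (1993).
\bibitem{BK} C. Broto and N. Kitchloo, \emph{Classifying spaces of Kac--Moody groups}, Math. Z. 240 (2002).
\bibitem{BLO} C. Broto, R. Levi and B. Oliver, \emph{Discrete models for the $p$-local homotopy theory of compact Lie groups and $p$-compact groups}, Geom. Topol. 11 (2007).
\bibitem{BZ} C. Broto and S. Zarati, \emph{Nil-localization of unstable algebras over the Steenrod algebra}, Math. Z. 199 (1988).
\bibitem{CC} J. Cantarero and N. Castellana, \emph{Unitary embeddings of finite loop spaces}, arXiv:1310.2848.
\bibitem{CCS} N. Castellana, J. A. Crespo and J. Scherer, \emph{Deconstructing Hopf spaces}, Invent. Math. 167 (2007).
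\bibitem{DW91} W. G. Dwyer and C. W. Wilkerson, \emph{Smith theory and the functor $T$}, Comment. Math. Helv. 66 (1991).
\bibitem{DW92} W. G. Dwyer and C. W. Wilkerson, \emph{A cohomology decomposition theorem}, Topology 31 (1992).
\bibitem{DW94} W. G. Dwyer and C. W. Wilkerson, \emph{Homotopy fixed-point methods for Lie groups and finite loop spaces}, Ann. of Math. 139 (1994).
\bibitem{DW95} W. G. Dwyer and C. W. Wilkerson, \emph{The center of a $p$-compact group}, Contemp. Math. 181 (1995).
\bibitem{DZ} W. G. Dwyer and A. Zabrodsky, \emph{Maps between classifying spaces}, Lecture Notes in Math. 1298 (1987).
\bibitem{Ev} L. Evens, \emph{The cohomology ring of a finite group}, Trans. Amer. Math. Soc. 101 (1961).
\bibitem{He} H.-W. Henn, \emph{Commutative algebra of unstable $K$-modules, Lannes' $T$-functor and equivariant mod-$p$ cohomology}, J. Reine Angew. Math. 478 (1996).
\bibitem{La} J. Lannes, \emph{Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. IH\'ES 75 (1992).
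\bibitem{DAG} J. Lurie, \emph{Derived algebraic geometry XIII: Rational and $p$-adic homotopy theory}, 2011.
\bibitem{SAG} J. Lurie, \emph{Spectral algebraic geometry}, 2018.
\bibitem{MS} P. A. Minh and P. Symonds, \emph{Cohomology and finite subgroups of profinite groups}, Proc. Amer. Math. Soc. 132 (2004).
\bibitem{Mol} J. M. M{\o}ller, \emph{$N$-determined $2$-compact groups I, II}, Fund. Math. 195 and 196 (2007).
\bibitem{Mor} F. Morel, \emph{Ensembles simpliciaux profinis et interpr\'etation g\'eom\'etrique du foncteur $T$}, Bull. Soc. Math. France 124 (1996).
\bibitem{No} D. Notbohm, \emph{Maps between classifying spaces}, Math. Z. 207 (1991).
\bibitem{Pa} J. Pardon, \emph{Enough vector bundles on orbispaces}, Compos. Math. 158 (2022).
\bibitem{Qu} D. Quillen, \emph{The spectrum of an equivariant cohomology ring I, II}, Ann. of Math. 94 (1971).
\bibitem{Re} D. L. Rector, \emph{Noetherian cohomology rings and finite loop spaces with torsion}, J. Pure Appl. Algebra 32 (1984).
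\bibitem{Se} J.-P. Serre, \emph{Sur la dimension cohomologique des groupes profinis}, Topology 3 (1965).
\bibitem{Ve} B. B. Venkov, \emph{Cohomology algebras for some classifying spaces}, Dokl. Akad. Nauk SSSR 127 (1959).
\bibitem{Wa} C. T. C. Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. 81 (1965).
\end{thebibliography}
\end{document}
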